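# Soliton Dynamics on the Kinetic Time Scale for Damped Stochastic Nonlinear Schrödinger Equation with Multiplicative Noise and Its Splitting Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic stochastic nonlinear Schrödinger (NLS) equation on the line, with homogeneous multiplicative noise of size $\varepsilon$ and damping of size $\varepsilon^2$. We work on the time scale $\varepsilon^{-2}$, on which these perturbations have an effect of order one. For every initial datum in $\mathbb H^2$, we prove that as $\varepsilon\to0$ the solution resolves, at most times, into single solitons and a remainder that is small in $L^\infty$. The amplitudes obey an explicit ordinary differential equation. The velocities of solitons with distinct amplitudes become independent time-changed Brownian motions. Neither smallness of the radiation nor an adiabatic hypothesis is assumed. The splitting process has the same limit when its step size tends to zero, with no relation between the step size and $\varepsilon$.

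**AMS subject classifications.** 60H15, 35Q55, 37K40, 60H35.

## 1. Introduction

Stochastic partial differential equations are basic models for waves in fluctuating media. In applications the fluctuations and the losses are often weak, and they matter because they accumulate over long distances. When the nonlinearity is not monotone, little is known about exact or numerical solutions on such scales.

The stochastic NLS equation is a standard example; see [2] for its well-posedness. In this paper we consider
$$
du=\big(\mathbf i u_{xx}+2\mathbf i|u|^2u-\varepsilon^2\alpha u\big)dt+\mathbf i\varepsilon u\,dW(t)\quad\text{in }\mathbb R\times(0,\infty),\qquad u(0)=u_0. \tag{1.1}
$$
Here $\alpha\in\mathbb R$, and $W$ is a real, spatially homogeneous $Q$-Wiener process with spectral density $r$ and variance $F_Q=\int r$. The case $\alpha=\frac12F_Q$ conserves the charge. For $\varepsilon=0$, the profile $\eta e^{\mathbf ipx}\operatorname{sech}(\eta x)$ generates a soliton of amplitude $\eta$ and velocity $2p$.

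For trace class noise, Cui and Hong [5] proved exponential stability and time-independent error bounds for a splitting scheme, provided that $\alpha-\frac12F_Q$ has a positive lower bound. They also raised the question of how damping, nonlinearity and noise interact over long times. Their bounds do not describe the shape of the solution, and they do not cover the conservative case. See [6] for finite time error bounds and [7] for the effect of damping on blow-up.

For the focusing equation, the central part of this question is the fate of solitons. Formal perturbation theory [13, 15, 16] predicts that they diffuse and lose amplitude by radiation on the kinetic time scale $\varepsilon^{-2}$; see [8, 20] for simulations. For a time-independent random medium, Garnier [11] derived effective equations under an adiabatic hypothesis on the radiation. The rigorous works [3, 4, 9] concern fixed time intervals, or solutions that remain close to a solitary wave in the energy space. The averaging theorem of [19] concerns the viscous KdV equation on a circle. Soliton resolution is known for the unperturbed equation with weighted, generic data [1].

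The obstacle at times of order $\varepsilon^{-2}$ is that the radiation carries a charge of order one. It might contain new solitons, and these might form bound states with the original ones.

In this article, we determine the limit of (1.1) on the kinetic time scale for arbitrary data in $\mathbb H^2$ (Theorem 4.1). In the slow time $s=\varepsilon^2t$, each soliton evolves by
$$
d\eta=-\big[(2\alpha-F_Q)\eta+\Gamma(\eta)\big]ds,\qquad dp=\sigma(\eta)\,dB, \tag{1.2}
$$
where $B$ is a Brownian motion and
$$
\Gamma(\eta)=\frac\pi4\iint\frac{\ell^4\operatorname{sech}^2\frac{\pi(q+\ell)}{2\eta}}{(\eta^2+q^2)^2}\,r(\ell)\,dq\,d\ell,\qquad
\sigma^2(\eta)=\int\ell^2\Big(\frac{\pi\ell/2\eta}{\sinh(\pi\ell/2\eta)}\Big)^2r(\ell)\,d\ell .
$$
No soliton is created, and the remainder vanishes in $L^\infty$. In particular, all solitons decay exactly when $\alpha\ge\frac12F_Q$. The same limit holds for the splitting process of [5]. To our knowledge, this is the first unconditional derivation of soliton perturbation theory on the kinetic time scale for a stochastic NLS equation.

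The coefficients in (1.2) come from perturbing the scattering data, as in [15, 16]. What is new is the proof that the solution is locally a single soliton. We pass to the limit modulo translations, in the spirit of [21]. An interaction virial identity, as in [22], helps to show that any other limiting state contains two solitons with equal velocities. We then prove that the noise gives the difference of these velocities a positive quadratic variation. By the occupation time formula, such states occupy no time.

The paper is arranged as follows. Section 2 gives a priori estimates and the evolution of the eigenvalues. Section 3 contains two rigidity results for the deterministic equation. Section 4 proves convergence for the equation and for the splitting process.

## 2. Some properties for weakly damped stochastic NLS equation

We begin with notation and assumptions. Let $\|\cdot\|$ be the norm of $L^2(\mathbb R;\mathbb C)$, let $\mathbb H^m$ be the Sobolev spaces, and put $T_zf=f(\cdot+z)$ and $\hat f(\ell)=\int e^{-\mathbf i\ell x}f\,dx$. Throughout, $u_0\in\mathbb H^2$ is deterministic and $S>0$ is fixed.

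Let $\varrho\neq0$ be a real Schwartz function and $\{e_j\}$ an orthonormal basis of $L^2(\mathbb R;\mathbb R)$. We take $W=\sum_jq_j\beta_j$, where $q_j=\varrho*e_j$ and the $\beta_j$ are independent Brownian motions. Then
$$\sum_jq_j(x)q_j(y)=R(x-y),\qquad R(x)=\int e^{\mathbf i\ell x}r(\ell)d\ell,\qquad r=|\hat\varrho|^2/2\pi .$$
Put $\gamma=\alpha-\frac12F_Q$ and $\Sigma=-R''$. For real functions $f,g$, put
$$\mathcal C(f,g)=\iint\Sigma(x-y)f(x)g(y)\,dx\,dy,\qquad\text{so that}\qquad \mathcal C(f,f)=\int\ell^2|\hat f|^2r\,d\ell .$$

A *soliton* is a function $e^{\mathbf i\theta}T_z(\eta e^{\mathbf ipx}\operatorname{sech}\eta x)$ with $\eta>0$. Let $\Phi_t$ be the flow of (1.1) with $\varepsilon=0$. It is weakly continuous on bounded subsets of $\mathbb H^2$, by compactness and uniqueness. It conserves $M(u)=\|u\|^2$ and
$$H(u)=\int|u_x|^2-|u|^4,\qquad H_2(u)=\int|u_{xx}|^2-6|u|^2|u_x|^2-\big((|u|^2)_x\big)^2+2|u|^6 .$$

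For $\tau\in(0,1]$ and $t_m=m\tau$, the splitting process is defined by $u_\tau(0-)=u_0$ and
$$u_\tau(t)=e^{-\varepsilon^2\gamma(t-t_m)+\mathbf i\varepsilon(W(t)-W(t_m))}\,\Phi_\tau u_\tau(t_m-),\qquad t\in[t_m,t_{m+1}). \tag{2.1}$$
We let $\tau=0$ stand for (1.1), and we write $u$ in both cases. A smooth functional conserved by $\Phi_t$ has the same Itô differential in both cases, since only the noise and the damping contribute to it.

Local well-posedness in $\mathbb H^2$ follows by contraction, because $\sum_j\|q_ju\|_{\mathbb H^2}^2\le C\|u\|_{\mathbb H^2}^2$. Itô's formula for $H$ and $H_2$ is justified by regularization, as in [2].

**Lemma 2.1.** *The process $u$ is global and $\|u(t)\|=e^{-\gamma\varepsilon^2t}\|u_0\|$. Moreover:*

*(i) $\sup_{t\le S\varepsilon^{-2}}\|u(t)\|_{\mathbb H^2}$ is bounded in probability, uniformly in $\varepsilon\in(0,1]$ and $\tau\in[0,1]$.*

*(ii) For each $t>0$, $\int_0^S\|u(s\varepsilon^{-2}+t)-\Phi_tu(s\varepsilon^{-2})\|ds\to0$ in probability as $(\varepsilon,\tau)\to0$.*

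*Proof.* The charge law follows from Itô's formula. In slow time, the drift and the bracket density of $H(u)$ are bounded by $C(1+\|u_x\|^2)$. The Gagliardo–Nirenberg inequality gives $\|u_x\|^2\le2H+C$. Hence the Burkholder–Davis–Gundy and Gronwall inequalities bound $\mathbb E\sup\|u\|^2_{\mathbb H^1}$.

Until $\|u\|_{\mathbb H^1}$ reaches a level $L$, the drift of $H_2(u)$ and the square root of its bracket density are bounded by $C_L(1+\|u_{xx}\|^2)$. Also $\|u_{xx}\|^2\le2H_2+C_L$. The same inequalities give (i) and global existence.

For (ii), let $\tau>0$. On $[t_m,t_{m+1})$ put $t^-=t_m$, $t^+=t_{m+1}$ and $u^D(t)=\Phi_{t-t_m}u(t_m-)$. For $\tau=0$, put $t^\pm=t$ and $u^D=u$. Define
$$Z(t)=\int_0^te^{-\mathbf iy^+\partial_x^2}\big(-\varepsilon^2\alpha u\,dy+\mathbf i\varepsilon u\,dW(y)\big).$$
Then
$$e^{-\mathbf it\partial_x^2}u^D(t)=u_0+2\mathbf i\int_0^te^{-\mathbf iy\partial_x^2}|u^D|^2u^D\,dy+Z(t^-).$$
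Let $\omega$ be the oscillation of $Z$ in $L^2$ on $[(t_0-1)\vee0,\,t_0+t+1]$. Then $\mathbb E\,\omega^2\le C_t\varepsilon^2$.

On the event that the $\mathbb H^2$ norm is at most $K$, Gronwall's inequality gives $\|u^D(t_0+t)-\Phi_tu^D(t_0)\|\le C_{K,t}\,\omega$. On this event we also have $\|u-u^D\|\le C_K\tau+\omega$ on $[t_0,t_0+t]$. Integrating in $t_0$ proves (ii). ∎

We next recall the Zakharov–Shabat problem. See [10] for the classical theory, and [17, 18] for potentials without decay assumptions. For $\operatorname{Im}k>0$ put
$$X=\begin{pmatrix}0&u\\-\bar u&\mathbf ik\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}\mathbf i|u|^2&ku+\mathbf iu_x\\-k\bar u+\mathbf i\bar u_x&\mathbf ik^2-\mathbf i|u|^2\end{pmatrix}.$$

**(F1)** For $u\in L^2$ there is a unique column solution of $\phi_x=X\phi$ tending to $(1,0)^T$ at $-\infty$. There is a unique row solution of $\chi_x=-\chi X$ tending to $(1,0)$ at $+\infty$. The product $a(k;u)=\chi\phi$ does not depend on $x$, and
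$$\phi_2(x)=-\int_{-\infty}^xe^{\mathbf ik(x-y)}\bar u\phi_1dy,\qquad\chi_2(x)=\int_x^\infty e^{\mathbf ik(y-x)}u\chi_1dy,\qquad a=1+\int u\phi_2 . \tag{2.2}$$
Since $X+X^*\le0$, we have $|\phi|,|\chi|,|a|\le1$. These functions are holomorphic in $k$ and smooth in $u\in L^2$. The derivatives of $a$ are bounded on bounded subsets of $L^2$, locally uniformly in $k$. Also $a(k;T_zu)=a(k;u)$ and $a(k;e^{\mathbf ipx}u)=a(k+p;u)$.

**(F2)** Along $\Phi_t$ in $\mathbb H^2$, we have $\phi_t=\mathcal B\phi$ and $\chi_t=-\chi\mathcal B$. In particular, $a$ is conserved.

**(F3)** Let $k_0=-p+\mathbf i\eta$ be a simple zero of $a(\cdot;w)$, with $w\in\mathbb H^2$. The Darboux transform $v=w+2\eta\,\phi_1\bar\phi_2/|\phi|^2$, evaluated at $k_0$, belongs to $\mathbb H^2$ and satisfies
$$a(k;v)=a(k;w)\frac{k-\bar k_0}{k-k_0}.$$
It commutes with $\Phi_t$ and $T_z$. If $v=0$, then $w$ is a soliton.

We call the zeros of $a(\cdot;u)$ the *eigenvalues* of $u$. We list them with multiplicity as $-p_j(u)+\mathbf i\eta_j(u)$, with $\eta_1\ge\eta_2\ge\cdots$. A finite list is completed by $\eta_j=p_j=0$.

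**Lemma 2.2.** *On bounded subsets of $\mathbb H^1$, we have $|a-1|\le C_\delta/|k|$ for $\operatorname{Im}k\ge\delta$. For $u\in\mathbb H^1$, we have $\sum_j\eta_j\le M/2$. If $u$ has no eigenvalue, then $H(u)\ge0$.*

*Proof.* The function $\bar u\phi_1$ is bounded in $\mathbb H^1$, and $|\xi-k|(1+|\xi|)\ge c_\delta|k|$ for real $\xi$. So (2.2) gives $\|\phi_2\|\le C_\delta/|k|$, which proves the first claim.

Let $k=\mathbf iy$ with $y$ large, and put $m=\phi_2/\phi_1$. Then $\log a=\int um$ and $m=-(y+\partial_x)^{-1}(\bar u+um^2)$. Hence $ym\to-\bar u$ uniformly. Plancherel's theorem gives
$$-y\log|a(\mathbf iy)|=M-Hy^{-2}+o(y^{-2}).$$
Since $|a|$ is bounded by the modulus of any finite Blaschke product of its zeros, $2\sum\eta_j\le M$.

If $a$ has no zero, then $-\log|a|$ is nonnegative and harmonic. By the Herglotz representation, $-y\log|a(\mathbf iy)|$ is nondecreasing in $y$. Therefore $H\ge0$. ∎

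Let $D$ be a disc whose closure lies in the upper half-plane, and suppose that $a\ne0$ on $\partial D$. Let $n_D(u)$ be the number of eigenvalues in $D$, and $z_D(u)$ their sum. Define
$$\rho(x)=\frac{\mathbf i\chi_2\phi_2(x)}a,\qquad
b(u)=-\frac{\phi_1\phi_2(0)}{a^2}\int_0^\infty\Sigma(y)e^{\mathbf iky}\chi_1\chi_2(y)\,dy-\frac{2\gamma}a(\chi_1u\phi_2)(0).$$
Put $\rho_D=\frac1{2\pi\mathbf i}\oint_{\partial D}\rho\,dk$ and $b_D=\frac1{2\pi\mathbf i}\oint_{\partial D}b\,dk$. Both vanish when $n_D=0$.

**Proposition 2.1.** *We have $\int\rho_D\,dx=n_D$. As long as $a(\cdot;u(t))\neq0$ on $\partial D$,*
$$dz_D=-\varepsilon\sum_j\Big(\int q_j'\rho_D\,dx\Big)d\beta_j-\varepsilon^2\Big(\int b_D(T_xu)\,dx\Big)dt. \tag{2.3}$$

*Proof.* Conjugation by $\operatorname{diag}(1,e^{\mathbf ih})$ shows that replacing $u$ by $e^{\mathbf ih}u$ amounts to replacing $k$ by $k+h'(x)$. The propagator $Y(x,y)$ of $\psi_x=X\psi$ satisfies
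$$aY_{22}(x,y)=\phi_2(x)\chi_2(y)+e^{\mathbf ik(x-y)}\chi_1(x)\phi_1(y).$$
By Duhamel's formula, the variation of $\log a$ up to second order in $h$ is therefore
$$\int h'\rho\,dx-\frac1{a^2}\iint_{x>y}h'(x)h'(y)e^{\mathbf ik(x-y)}\chi_1\chi_2(x)\,\phi_1\phi_2(y)\,dx\,dy .$$
Taking $h'$ constant gives $\int\rho=\partial_ka/a$, and hence $\int\rho_D=n_D$.

Since $(\chi_2\phi_2)'=-\chi_1u\phi_2-\chi_2\bar u\phi_1$, the derivative of $a$ in the direction $-\gamma u$ equals $-2\gamma\int\chi_1u\phi_2$.

In Stratonovich form, the perturbation in (1.1) is $-\varepsilon^2\gamma u\,dt+\mathbf i\varepsilon u\circ dW$. Moreover, $\sum_jq_j'(x)q_j'(y)=\Sigma(x-y)$. Thus $d\log a$ is the negative of the right side of (2.3), with $\rho,b$ in place of $\rho_D,b_D$. Finally, an integration by parts in $z_D=\frac1{2\pi\mathbf i}\oint k\,\partial_k\log a\,dk$ gives $dz_D=-\frac1{2\pi\mathbf i}\oint(d\log a)\,dk$. ∎

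The next lemma shows that spread-out radiation does not contribute to (2.3), whatever its charge. Let $\mathcal X$ be a closed ball of $\mathbb H^2$ centred at $0$, with the weak topology. It is compact and metrizable, and convergence in it is locally uniform convergence. For small $\kappa>0$ put
$$N(w)^2=\int e^{-\kappa|y|/4}|w(y)|^2dy,\qquad\text{so that}\qquad\int N(T_xw)^2dx=C\|w\|^2. \tag{2.4}$$

**Lemma 2.3.** *(i) If $w_n\to w$ in $\mathcal X$, then $\limsup|a(k;w_n)|\le|a(k;w)|$.*

*(ii) Consider the closed subset of $\mathcal X$ on which $|a|\ge c>0$ on $\partial D\cup\partial D'$, and assume $\operatorname{Im}k\ge\kappa$ on these circles. Let $f$ and $g$ be real or imaginary parts of $\rho_D$ and $\rho_{D'}$. Then the functionals*
$$b_D(w),\qquad\rho_D(0),\qquad f(0)\int\Sigma(y)g(y)\,dy$$
*are continuous on this set and bounded by $CN(w)^3$.*

*Proof.* Along a subsequence, the solutions $\phi,\chi$ for $w_n$ converge locally uniformly to solutions for $w$ that are bounded by $1$. Wronskians of column solutions are multiples of $e^{\mathbf ikx}$, and those of row solutions are multiples of $e^{-\mathbf ikx}$. So the limits are $c_1\phi$ and $c_2\chi$, with $|c_1|,|c_2|\le1$. This proves (i). Since $a=\chi\phi$, both $\rho$ and $b$ are homogeneous of degree zero in $\phi$ and in $\chi$. Continuity now follows by dominated convergence.

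Write $N=N(w)$. By (2.2) and the equations for $\phi_1$ and $\chi_1$,
$$|\phi_2(x)|+|\chi_2(x)|\le CNe^{\kappa|x|/8},\qquad|\phi_1(x)-\phi_1(0)|+|\chi_1(x)-\chi_1(0)|\le CN^2e^{\kappa|x|/4}.$$
Let $\phi^0,\chi^0$ be the first two integrals in (2.2), with $\phi_1,\chi_1$ replaced by $1$. For $y\ge0$ we obtain
$$\phi_2(0)=\phi_1(0)\phi^0(0)+O(N^3),\qquad\chi_2(y)=\chi_1(0)\chi^0(y)+O(N^3e^{\kappa y/2}).$$
Also $\chi_1\phi_1(0)=a+O(N^2)$. Therefore
$$\rho(0)=\mathbf i\chi^0(0)\phi^0(0)+O(N^3),$$
$$b=-\phi^0(0)\Big[\int_0^\infty\Sigma(y)e^{\mathbf iky}\chi^0(y)dy+2\gamma w(0)\Big]+O(N^3).$$
The leading terms are holomorphic in the upper half-plane, so their contour integrals vanish. Since $g$ is bounded, all three bounds follow. ∎

**Lemma 2.4.** *A soliton $w$ with parameters $(\eta,p)$ has exactly one eigenvalue, namely $-p+\mathbf i\eta$. If it lies in $D$, then $\rho_D$ is real and*
$$\mathcal C(\rho_D,\rho_D)=\sigma^2(\eta),\qquad\int b_D(T_xw)dx=\mathbf i\Lambda(\eta),\qquad\text{where }\Lambda(\eta):=2\gamma\eta+\Gamma(\eta).$$

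*Proof.* By symmetry and scaling we may take $w=\operatorname{sech}x$; the scaling replaces $\ell$ by $\ell/\eta$. Then
$$\phi=\frac{(k-\mathbf i\tanh x,\,-\mathbf iw)^T}{k+\mathbf i},\qquad\chi=\frac{(k+\mathbf i\tanh x,\ \mathbf iw)}{k+\mathbf i},\qquad a=\frac{k-\mathbf i}{k+\mathbf i}.$$
Thus $\rho_D=\frac12\operatorname{sech}^2x$. Its Fourier transform is $(\pi\ell/2)/\sinh(\pi\ell/2)$, which gives $\sigma^2(1)$.

Next,
$$\int(k\pm\mathbf i\tanh x)\operatorname{sech}x\,e^{\pm\mathbf imx}dx=\pi(k-m)\operatorname{sech}\frac{\pi m}2 .$$
Plancherel's theorem therefore yields
$$\int b(T_xw)dx=\frac{4\mathbf i\gamma k}{k^2+1}-\frac{\mathbf i\pi}{2(k^2+1)^2}\iint\frac{\ell^2(k-m)^2\operatorname{sech}^2\frac{\pi m}2}{k+\ell-m}\,r(\ell)\,dm\,d\ell .$$
The first term has residue $2\mathbf i\gamma$ at $k=\mathbf i$. In the second term, put $q=m-\ell$ and write
$$\frac{(k-m)^2}{k-q}=k-m-\ell+\frac{\ell^2}{k-q}.$$
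The terms $m$ and $\ell$ vanish by parity, and $k/(k^2+1)^2$ has no residue. By parity again, only the part of $\operatorname{Res}_{k=\mathbf i}\big[(k^2+1)^{-2}(k-q)^{-1}\big]$ that is even in $q$ contributes. The residues at $\mathbf i$, $-\mathbf i$ and $q$ sum to zero, so this even part is $-\frac12(1+q^2)^{-2}$. Hence the second term has residue $\mathbf i\Gamma(1)$. ∎

**Remark 2.1.** We have $\Gamma(\eta)/\eta=\int G(\ell/\eta)r(\ell)d\ell$, where
$$G(\ell)=\frac\pi4\int\frac{\ell^4\operatorname{sech}^2(\pi m/2)}{(1+(m-\ell)^2)^2}\,dm .$$
Here $G(\ell)\le C\min(1,\ell^4)$, and $G(\ell)\to1$ as $|\ell|\to\infty$. So $\Gamma(\eta)/\eta$ is smooth, positive and bounded. It tends to $F_Q$ as $\eta\to0$ and to $0$ as $\eta\to\infty$. The equation $\dot\eta=-\Lambda(\eta)$ therefore generates a global flow $\varphi_s$ on $(0,\infty)$, with $e^{-C|s|}\le\varphi_s(\eta)/\eta\le e^{C|s|}$. We set $\varphi_s(0)=0$.

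## 3. Rigidity of stationary states

We call a finite Borel measure $\mu$ on $\mathbb H^2\setminus\{0\}$ *stationary* if
$$\int\Psi\circ\Phi_t\,d\mu=\int\Psi\,d\mu$$
for every $t$ and every bounded, translation invariant Borel function $\Psi$. Restriction to a set that is invariant under $\Phi_t$ and $T_z$ preserves this property.

**Proposition 3.1.** *Let $\mu$ be stationary. For $\mu$-a.e. $w$, all eigenvalues are simple and have the same real part. Moreover, either $w$ is a soliton or $w$ has at least two eigenvalues.*

*Proof. Step 1: there is an eigenvalue.* Restrict $\mu$ to the set of $w$ that have no eigenvalue and satisfy $M,H\le L$. Put $J=2\operatorname{Im}(\bar ww_x)$. Along $\Phi_t$ we have
$$\partial_t|w|^2+J_x=0,\qquad J_t+\partial_x\big(4|w_x|^2-2|w|^4-(|w|^2)_{xx}\big)=0 .$$
Let $\vartheta(x)=\lambda\tanh(x/\lambda)$. The functional $\iint\vartheta(x-y)J(x)|w(y)|^2dx\,dy$ is bounded on our set and translation invariant. Its time derivative is
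$$\iint\vartheta'(x-y)\Big[(4|w_x|^2-2|w|^4)(x)\,|w(y)|^2-J(x)J(y)\Big]-\vartheta'''(x-y)|w(x)|^2|w(y)|^2\,dx\,dy .$$
By stationarity, this expression has $\mu$-integral zero.

Put $p=\frac1{2M}\int J$ and $\tilde w=e^{-\mathbf ipx}w$. Letting $\lambda\to\infty$, we get
$$\int2M\big(\|\tilde w_x\|^2+H(\tilde w)\big)d\mu=0 .$$
The function $\tilde w$ has no eigenvalue, so $H(\tilde w)\ge0$ by Lemma 2.2. The integrand is thus strictly positive, and the restricted measure is zero.

*Step 2: simplicity and equal real parts.* Suppose that a real, translation invariant Borel function satisfies $\Psi(\Phi_tw)=\Psi(w)+tv(w)$. Then $v=0$ a.e., since the law of $\Psi\circ\Phi_t$ does not depend on $t$.

Put $\tilde\phi=e^{\mathbf ikx}(-\chi_2,\chi_1)^T$. It solves $\psi_x=X\psi$, and $e^{\mathbf ik^2t}\tilde\phi$ solves $\psi_t=\mathcal B\psi$. Also $\det(\phi,\tilde\phi)=e^{\mathbf ikx}a$. At an eigenvalue $k_j$ of multiplicity $n$, we therefore have $\phi=c(k)\tilde\phi$ modulo $(k-k_j)^n$, with $c(k_j)\ne0$. Modulo the same power,
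$$c(k;T_z\Phi_tw)=e^{\mathbf ikz+\mathbf ik^2t}c(k;w).$$

If $n\ge2$, then $\operatorname{Re}(c'/c)(k_j)$ is translation invariant and has slope $-2\eta_j\neq0$ in time. For two eigenvalues $k_i,k_j$, the function $\eta_i^{-1}\log|c(k_i)|-\eta_j^{-1}\log|c(k_j)|$ is translation invariant and has slope $2(p_i-p_j)$. Hence, almost everywhere, $n=1$ and $p_i=p_j$.

*Step 3: one eigenvalue.* Restrict $\mu$ to the set of $w$ that have exactly one eigenvalue, which is simple, and that are not solitons. By (F3), the Darboux transform maps this measure to a stationary measure carried by nonzero functions without eigenvalues. By Step 1, that measure is zero. ∎

The deterministic equation does have stationary bound states with several eigenvalues. The next lemma shows that the noise always affects their relative velocities.

We use the following unique continuation theorem [14, 23]. Let $I$ be an open interval, and let $z\in C(I;\mathbb H^2)\cap C^1(I;L^2)$ satisfy $|\mathbf iz_t+z_{xx}|\le C|z|$. If $z$ vanishes on $I\times I'$ for some nonempty open interval $I'$, then $z$ vanishes on $I\times\mathbb R$.

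**Lemma 3.1.** *Let $w_0\in\mathbb H^2$ have simple eigenvalues $k_1\ne k_2$ with the same real part. Let $\rho_j(t,\cdot)$ be the residue at $k_j$ of $\rho$ for $w=\Phi_tw_0$. For $n_1,n_2>0$, put $f=\operatorname{Re}(\rho_1/n_1-\rho_2/n_2)$. Then $\mathcal C(f,f)>0$ for some rational $t$.*

*Proof.* Suppose not. At $k_j$ we have $\phi=c\tilde\phi$, which gives $|\rho_j|\le Ce^{-\eta_j|x|}$. So $\hat f$ is analytic. Since $r>0$ on an open set, $\mathcal C(f,f)=0$ implies $f=0$. By continuity, $f=0$ for all $t$. As $\int\rho_j=1$, we obtain $n_1=n_2$ and $\operatorname{Re}\rho_1=\operatorname{Re}\rho_2$.

After a Galilean transformation, we may assume $k_j=\mathbf i\eta_j$. At $k=k_j$ define
$$P_j=\frac{\mathbf i\chi_2\phi_1}{\partial_ka},\qquad P_j^*=\frac{\mathbf i\chi_1\phi_2}{\partial_ka},\qquad g_j=P_j+\overline{P_j^*},\qquad h_j=P_j-\overline{P_j^*}.$$
Since $\chi_1\phi_1=-\chi_2\phi_2$ at $k_j$, the equations in $x$ give
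$$
\begin{aligned}
\operatorname{Re}\rho_j'&=-\operatorname{Re}(\bar wg_j),&\qquad g_j'&=\eta_jh_j+4w\operatorname{Re}\rho_j,\\
\operatorname{Im}\rho_j'&=-\operatorname{Im}(\bar wh_j),& h_j'&=\eta_jg_j+4\mathbf iw\operatorname{Im}\rho_j .
\end{aligned}\tag{3.1}
$$
Together with (F2), they also show that $g_j$ solves the linearized equation
$$\mathbf ig_t+g_{xx}+4|w|^2g+2w^2\bar g=0. \tag{3.2}$$

Put $g=g_1-g_2$. By (3.1), $\operatorname{Re}(\bar wg)=0$. By (3.2),
$$\partial_t\operatorname{Re}(\bar wg)+\partial_x\operatorname{Im}(\bar wg_x-\bar w_xg)=0 .$$
Hence the integrable function $\operatorname{Im}(\bar wg_x-\bar w_xg)$ is constant in $x$, and so it vanishes.

On an open rectangle where $w\ne0$, we can write $g=\mathbf i\theta w$ with $\theta$ real. The last identity becomes $\theta_x|w|^2=0$. Since $\mathbf iw$ also solves (3.2), we then get $\theta_t=0$. By unique continuation, $g=\mathbf i\theta w$ with constant $\theta$ on a whole horizontal strip.

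Fix a time in this strip. By (3.1), $g'=\eta_1h_1-\eta_2h_2$, and therefore
$$(\eta_1\operatorname{Im}\rho_1-\eta_2\operatorname{Im}\rho_2)'=-\operatorname{Im}(\bar wg')=-\tfrac\theta2(|w|^2)' .$$
It follows that
$$\eta_1\operatorname{Im}\rho_1-\eta_2\operatorname{Im}\rho_2=-\tfrac\theta2|w|^2 .$$
Integrating and using $\int\rho_j=1$, we find $\theta=0$. Thus
$$g_1=g_2,\qquad\eta_1h_1=\eta_2h_2,\qquad\eta_1\operatorname{Im}\rho_1=\eta_2\operatorname{Im}\rho_2 .$$
Differentiating the second equality gives $\eta_1^2g_1=\eta_2^2g_2$. Since $\eta_1\ne\eta_2$, we conclude that $g_1=0$. Then $\operatorname{Re}\rho_1$ is constant, which contradicts $\int\rho_1=1$. ∎

## 4. Convergence on the kinetic time scale

We can now state the main result. Put $\bar\eta_j(s)=\varphi_s(\eta_j(u_0))$, so that $\bar\eta_j$ solves the first equation in (1.2).

**Theorem 4.1.** *Let $u_0\in\mathbb H^2$, $\alpha\in\mathbb R$ and $S>0$. Let $u$ be the solution of (1.1) or the splitting process (2.1), and put $U(s)=u(s\varepsilon^{-2})$. The following hold as $(\varepsilon,\tau)\to(0,0)$.*

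*(i) In probability,*
$$\sup_{s\le S}\ \sup_j|\eta_j(U(s))-\bar\eta_j(s)|\to0 .$$

*(ii) Consider finitely many indices $j$ such that $\eta_j(u_0)$ is positive and occurs only once in the list of amplitudes. Then the processes $p_j(U(\cdot))$ converge jointly in law, for the uniform topology on $[0,S]$, to*
$$p_j(u_0)+\int_0^s\sigma(\bar\eta_j)\,dB_j,$$
*where the $B_j$ are independent Brownian motions.*

*(iii) In measure on $[0,S]\times\Omega$,*
$$\inf_{x_j,\xi_j,\theta_j\in\mathbb R}\Big\|U(s)-\sum_j\bar\eta_j(s)e^{\mathbf i(\xi_jx+\theta_j)}\operatorname{sech}\big(\bar\eta_j(s)(x-x_j)\big)\Big\|_{L^\infty}\to0 .$$
*In the same sense, $\|U(s)\|_{L^\infty}\to\bar\eta_1(s)$, and for $2<q<\infty$,*
$$\|U(s)\|_{L^q}^q\to\|\operatorname{sech}\|_{L^q}^q\sum_j\bar\eta_j(s)^{q-1}.$$

We first extract a limit and then identify it in two lemmas. Take any sequence $(\varepsilon_n,\tau_n)\to0$. Write $U_n$ for the corresponding processes and $A^n_s=a(\cdot;U_n(s))$.

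Fix $\vartheta_0\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. For a disc $D$ with rational centre and radius, and for $L\in\mathbb N$, put
$$Z_{D,L}(u)=\vartheta_0\Big(L^{-1}\oint_{\partial D}|a|^{-2}|dk|\Big)z_D(u).$$
The derivative $\partial_ka$ is bounded on $\partial D$, so $|a|\ge c(D,L)>0$ there wherever the cutoff is nonzero. By (F1), $Z_{D,L}$ is a smooth functional on $L^2$, with derivatives bounded on bounded sets.

By Itô's formula, $Z_{D,L}(U_n(s))$ is a continuous semimartingale. Its drift and its brackets are Lipschitz in $s$, uniformly in $n$. The same holds for $A^n_s(k)$, and $|A^n_s|\le1$.

It follows that the following countable family is tight:

- the processes $A^n$;
- the drifts, martingale parts and mutual brackets of the $Z_{D,L}(U_n)$;
- the suprema $\sup_{s\le S+1}\|U_n(s)\|_{\mathbb H^2}$;
- the integrals in Lemma 2.1(ii), for rational $t>0$.

Pass to a subsequence and apply Skorokhod's theorem, carrying copies of the $U_n$ along. We may then assume that this family converges almost surely. In particular, $A^n_s\to A_s$ uniformly in $s$ and locally uniformly in $k$.

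By uniform integrability, the limits $Z_{D,L}(s)$ are continuous semimartingales in a common filtration. Their drifts and brackets are the limits of those of $Z_{D,L}(U_n)$. By Lemma 2.2, the zeros of $A_s$ with $\operatorname{Im}k\ge\delta$ lie in a compact set that does not depend on $s$.

We say that $(D,L)$ is *admissible* at $s$ if $\oint_{\partial D}|A_s|^{-2}|dk|<L$. This is an open condition in $s$. When it holds, $Z_{D,L}(s)$ is the sum of the zeros of $A_s$ in $D$, and we denote it by $z_D(s)$.

The next lemma is pathwise. We fix a sample point and a ball $\mathcal X$ containing all $U_n(s)$. We may pass to further subsequences depending on the sample point, since this does not change the limits above.

**Lemma 4.1.** *For a.e. $s$ there is a measure $\mu_s$ on $\mathcal X\setminus\{0\}$ with the following properties.*

*(a) The measure $M\mu_s$ is finite and stationary, and $|A_s|\le|a(\cdot;w)|$ for $\mu_s$-a.e. $w$.*

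*(b) For admissible discs, $A_s$ has $\int n_D\,d\mu_s$ zeros in $D$. The drift density of $z_D$ is*
$$-\int\Big(\int b_D(T_xw)\,dx\Big)\mu_s(dw).$$
*The bracket density of a real or imaginary part of $z_D$ with one of $z_{D'}$ is $\int\mathcal C(f,g)\,d\mu_s$. Here $f$ and $g$ are the corresponding parts of $\rho_D$ and $\rho_{D'}$.*

*Proof.* Define measures on $[0,S]\times(\mathcal X\setminus\{0\})$ by
$$\mathfrak m_n[F]=\int_0^S\int_{\mathbb R}F(s,T_xU_n(s))\,dx\,ds .$$
By (2.4), they are locally bounded. So a subsequence converges vaguely to a measure of the form $\mathfrak m=ds\,\mathfrak m_s$. For a.e. $s$, the measure $\mathfrak m_s$ is translation invariant and $\int|w(0)|^2d\mathfrak m_s<\infty$.

Let $F$ be weakly continuous on bounded sets, and suppose it vanishes where $N\le\delta$. By (2.4) and uniform continuity, $w\mapsto\int F(T_xw)dx$ is bounded and uniformly $L^2$-continuous on balls of $\mathbb H^2$. The function $F\circ\Phi_t$ is of the same type as $F$ on $\mathcal X$, because $\Phi_t$ is weakly continuous and fixes $0$. Hence Lemma 2.1(ii) shows that $\mathfrak m_s$ is invariant under $\Phi_t$ for a.e. $s$. This holds first for rational $t$, and then for all $t$ by continuity.

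Put $\mu_s(dw)=|w(0)|^2M(w)^{-1}\mathfrak m_s(dw)$. Insert $1=\int|w(x)|^2M^{-1}dx$ and use translation invariance. This gives
$$\int F\,d\mathfrak m_s=\int\Big(\int F(T_xw)\,dx\Big)\mu_s(dw) \tag{4.1}$$
for every nonnegative or integrable $F$. Now let $\Psi$ be bounded and translation invariant, and apply (4.1) to $F(w)=\Psi(\Phi_tw)|(\Phi_tw)(0)|^2$. The left side does not depend on $t$, so $M\mu_s$ is stationary.

Every point in the support of $\mathfrak m$ is a limit of points $(s_n,T_{x_n}U_n(s_n))$, along a subsequence. Lemma 2.3(i) therefore gives the inequality in (a).

For (b), consider a time interval on which the discs are admissible. By Proposition 2.1, each quantity in (b) has, at finite $n$, the form $\int F(T_xU_n(s))dx$. Here $F$ is one of the functionals in Lemma 2.3(ii). The region $N\le\delta$ contributes at most $C\delta$, by that lemma and (2.4). On the remaining region we use vague convergence. Formula (4.1) then gives (b). ∎

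**Lemma 4.2.** *Almost surely, for a.e. $s$, the measure $\mu_s$ is carried by solitons. Consequently, for admissible discs,*
$$\frac d{ds}\operatorname{Im}z_D=-\sum_{k\in D}\Lambda(\operatorname{Im}k),\qquad
\frac d{ds}[\operatorname{Re}z_D,\operatorname{Re}z_{D'}]=\sum_{k\in D\cap D'}\sigma^2(\operatorname{Im}k), \tag{4.2}$$
*and $\operatorname{Re}z_D$ has zero drift. The sums run over the zeros of $A_s$, with multiplicity.*

*Proof.* Consider the countably many continuous semimartingales
$$Y=\operatorname{Re}\big(Z_{D,L}/n_1-Z_{D',L}/n_2\big),\qquad n_1,n_2\in\mathbb N .$$
The occupation time formula gives $\int\mathbf 1_{\{Y=0\}}d[Y]=0$. So for a.e. $s$, and for all these $Y$ at once, $Y(s)=0$ implies that the density of $[Y]$ vanishes at $s$. Fix such an $s$ at which Lemma 4.1 also holds.

Suppose that $A_s$ has distinct zeros $k_1,k_2$ with the same real part, of multiplicities $n_1,n_2$. Choose admissible discs $D,D'$ that isolate them. Then $Y(s)=0$. By Lemma 4.1(b), the function $f=\operatorname{Re}(\rho_D/n_1-\rho_{D'}/n_2)$ satisfies $\mathcal C(f,f)=0$ for $\mu_s$-a.e. $w$.

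This condition is translation invariant. By stationarity, for $\mu_s$-a.e. $w$ it holds at $\Phi_tw$ for all rational $t$. By Lemma 4.1(a), the eigenvalues of $w$ are zeros of $A_s$, and by Proposition 3.1 they are simple. Lemma 3.1 now shows that $\mu_s$-almost no $w$ has both $k_1$ and $k_2$ as eigenvalues.

There are only countably many such pairs. Hence, by Proposition 3.1, $\mu_s$-a.e. $w$ is a soliton.

By Lemma 4.1(b), the $\mu_s$-measure of the solitons with eigenvalue $k$ equals the multiplicity of $k$ as a zero of $A_s$. Lemma 2.4 then gives the drift and the brackets. Since $\rho_D$ is real for solitons, $\operatorname{Im}z_D$ has zero bracket. Its martingale part is therefore constant on intervals of admissibility, and (4.2) follows. ∎

*Proof of Theorem 4.1.* (i) Let $k_0$ be a zero of $A_{s_0}$ of multiplicity $m$. We claim that, for $s$ near $s_0$, all $m$ zeros of $A_s$ near $k_0$ have imaginary part $\varphi_{s-s_0}(\operatorname{Im}k_0)$. We argue by induction on $m$.

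Choose a disc $D$ isolating $k_0$, and an interval $I\ni s_0$ on which $D$ is admissible. Let $E$ be the set of $s\in I$ at which all $m$ zeros in $D$ coincide. It is closed in $I$ and contains $s_0$. If $m=1$, then $E=I$.

On $I\setminus E$ all multiplicities are smaller than $m$. By the induction hypothesis, the multiset of numbers $\varphi_{-s}(\operatorname{Im}k)$, over the zeros $k\in D$, is locally constant there. Each component of $I\setminus E$ has an endpoint in $E$. By continuity, the $m$ imaginary parts are therefore equal throughout $I$. By (4.2), their common value solves $\dot\eta=-\Lambda(\eta)$. This proves the claim.

Fix $y>0$. The zeros with $\operatorname{Im}k=\varphi_s(y)$ stay in a compact subset of the upper half-plane. By the claim, their number is locally constant in $s$, and hence constant. Thus the imaginary parts of the zeros of $A_s$ are exactly the positive numbers $\bar\eta_j(s)$. Hurwitz's theorem and Lemma 2.2 give (i) along our subsequence. Since the limit is deterministic, (i) holds in general.

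(ii) For the indices considered, the corresponding zero $k_j(s)$ is simple for all $s$, because $\varphi_s$ is injective. Locally in time it equals $z_D(s)$ for an admissible disc. Choose these discs successively at stopping times. Lemma 4.2 then shows that the processes $-\operatorname{Re}k_j$ are continuous local martingales, with deterministic brackets $\delta_{ij}\int_0^s\sigma^2(\bar\eta_j)$. Lévy's characterization identifies their joint law, and (ii) follows.

(iii) Fix a sample point. Let $\mathcal Z\subset[0,S]\times\mathcal X$ be the set of $(s,w)$ such that $w$ is zero, or $w$ is a soliton whose eigenvalue is a zero of $A_s$. This set is closed, and it carries $\mathfrak m$.

Translations act equicontinuously on $\mathcal X$. So if $(s,T_xU_n(s))$ has distance at least $\delta$ from $\mathcal Z$, its distance is at least $\delta/2$ for all points in an interval of fixed length around $x$. Vague convergence therefore implies
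$$\sup_x\operatorname{dist}\big((s,T_xU_n(s)),\mathcal Z\big)\to0\quad\text{in measure in }s .$$
Along a further subsequence, this holds for a.e. $s$.

Fix such an $s$. We use the profile decomposition for bounded sequences in $\mathbb H^1(\mathbb R)$ [12]. Along a subsequence of any given subsequence, there are mutually diverging centres $x_n^i$ and weak limits $w_i$ of $T_{x_n^i}U_n(s)$ such that
$$\lim_{I\to\infty}\limsup_n\Big\|U_n(s)-\sum_{i\le I}T_{-x^i_n}w_i\Big\|_{L^\infty}=0 .$$
Each nonzero $w_i$ is a soliton whose eigenvalue is a zero of $A_s$. For an admissible disc, Lemma 2.3 and (2.4) give
$$n_D(U_n(s))=\int\rho_D(x)\,dx\ \longrightarrow\ \sum_in_D(w_i).$$
So each zero of $A_s$ occurs among the profiles exactly as often as its multiplicity. By (i), the amplitudes of the nonzero profiles are the positive $\bar\eta_j(s)$. These are summable, by Lemma 2.2 and Remark 2.1.

The centres diverge from each other and the charge is bounded, so all three limits in (iii) hold at this $s$. The subsequence principle completes the proof. ∎

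The theorem describes precisely how damping, nonlinearity and noise compete.

**Corollary 4.1.** *Let $\bar\eta$ be one of the positive limiting amplitudes.*

*(i) If $\alpha\ge\frac12F_Q$, then $s^{-1}\log\bar\eta(s)\to-2\alpha$ as $s\to\infty$. This includes the conservative case.*

*(ii) If $0<\alpha<\frac12F_Q$, then sufficiently small amplitudes decay with exponential rate $2\alpha$, while sufficiently large ones grow with exponential rate $F_Q-2\alpha$.*

*Proof.* By Remark 2.1, $\Lambda(\eta)/\eta>2\alpha-F_Q$ for all $\eta>0$. This ratio tends to $2\alpha$ as $\eta\to0$ and to $2\alpha-F_Q$ as $\eta\to\infty$. ∎

Since the amplitudes are bounded by half the charge, Theorem 4.1(i) also gives a long-time error statement for the splitting process.

**Corollary 4.2.** *Let $u$ solve (1.1) and let $u_\tau$ be given by (2.1). As $(\varepsilon,\tau)\to(0,0)$ in any manner,*
$$\mathbb E\Big[\sup_{t\le S\varepsilon^{-2}}\sup_j|\eta_j(u(t))-\eta_j(u_\tau(t))|\Big]\to0 .$$
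*The velocities in Theorem 4.1(ii) have the same limit law for $u$ and $u_\tau$.*

**Remark 4.1.** The remainder in Theorem 4.1(iii) is not small in $L^2$. For a single soliton in the conservative case, it carries the limiting charge $2(\bar\eta_1(0)-\bar\eta_1(s))$, which tends to the whole charge as $s\to\infty$.

**Remark 4.2.** The proof uses compactness and gives no rate of convergence. It relies on the integrability of the cubic equation and on the homogeneity of the noise. The deterministic substep in (2.1) is exact, and its Crank–Nicolson discretization is not covered.

## References

[1] M. Borghese, R. Jenkins, and K. D. T.-R. McLaughlin, *Long time asymptotic behavior of the focusing nonlinear Schrödinger equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[2] A. de Bouard and A. Debussche, *The stochastic nonlinear Schrödinger equation in $H^1$*, Stochastic Anal. Appl. 21 (2003).

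[3] A. de Bouard and A. Debussche, *Random modulation of solitons for the stochastic Korteweg–de Vries equation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 24 (2007).

[4] A. de Bouard and R. Fukuizumi, *Modulation analysis for a stochastic NLS equation arising in Bose–Einstein condensation*, Asymptot. Anal. 63 (2009).

[5] J. Cui and J. Hong, *Analysis of a splitting scheme for damped stochastic nonlinear Schrödinger equation with multiplicative noise*, arXiv:1711.00516.

[6] J. Cui, J. Hong, Z. Liu, and W. Zhou, *Strong convergence rate of splitting schemes for stochastic nonlinear Schrödinger equations*, arXiv:1701.05680.

[7] J. Cui, J. Hong, and L. Sun, *On global existence and blow-up for damped stochastic nonlinear Schrödinger equation*, arXiv:1801.05630.

[8] A. Debussche and L. Di Menza, *Numerical simulation of focusing stochastic nonlinear Schrödinger equations*, Phys. D 162 (2002).

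[9] A. Debussche and E. Gautier, *Small noise asymptotic of the timing jitter in soliton transmission*, Ann. Appl. Probab. 18 (2008).

[10] L. D. Faddeev and L. A. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.

[11] J. Garnier, *Asymptotic transmission of solitons through random media*, SIAM J. Appl. Math. 58 (1998).

[12] P. Gérard, *Description du défaut de compacité de l'injection de Sobolev*, ESAIM Control Optim. Calc. Var. 3 (1998).

[13] J. P. Gordon and H. A. Haus, *Random walk of coherently amplified solitons in optical fiber transmission*, Opt. Lett. 11 (1986).

[14] V. Isakov, *Carleman type estimates in an anisotropic case and applications*, J. Differential Equations 105 (1993).

[15] V. I. Karpman and E. M. Maslov, *Perturbation theory for solitons*, Sov. Phys. JETP 46 (1977).

[16] D. J. Kaup and A. C. Newell, *Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory*, Proc. Roy. Soc. London Ser. A 361 (1978).

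[17] H. Koch and D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018).

[18] H. Koch and D. Tataru, *Multisolitons for the cubic NLS in 1-d and their stability*, Publ. Math. Inst. Hautes Études Sci. 139 (2024).

[19] S. B. Kuksin and A. L. Piatnitski, *Khasminskii–Whitham averaging for randomly perturbed KdV equation*, J. Math. Pures Appl. 89 (2008).

[20] A. Millet, S. Roudenko, and K. Yang, *Behavior of solutions to the 1D focusing stochastic $L^2$-critical and supercritical nonlinear Schrödinger equation with space-time white noise*, arXiv:2005.14266.

[21] C. Mukherjee and S. R. S. Varadhan, *Brownian occupation measures, compactness and large deviations*, Ann. Probab. 44 (2016).

[22] F. Planchon and L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[23] B.-Y. Zhang, *Unique continuation properties of the nonlinear Schrödinger equation*, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997).
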